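\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Strong property (T) in rank one]{Regularity of matrix coefficients and strong property (T) in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

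\begin{abstract}
We consider representations $\p$ of $Sp(n,1)$ on Hilbert spaces with $\Vert\pi(g)\Vert\leq Ce^{\alpha\ell(g)}$, where $\ell$ is the displacement of the origin of the quaternionic hyperbolic space. For any $\alpha<1$ and any $C$, we prove that if $n$ is large enough, these representations have a Kazhdan projection and every affine action with such a linear part has a fixed point. It follows that $Sp(\infty,1)$ has Lafforgue's strong property (T), although it acts transitively on a Gromov hyperbolic space. The range $\alpha<1$ is optimal. The proof transfers to rank one the argument which derives rigidity from the regularity of coefficients of a compact group. The relevant regularity is that of the central coefficients of $SU(2)$, and it can only be used after an analytic continuation.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the link between the regularity of matrix coefficients of compact groups and the rigidity of non-compact groups. Lafforgue discovered this link in \cite{Laf}. From a H\"older estimate for the pair $(SO(3),SO(2))$, he deduced that $SL(3,\R)$ has strong property (T): there is $\alpha>0$ such that, \emph{for every} $C$, the projection on invariant vectors is a norm limit of averaging operators in all representations with $\Vert\pi(g)\Vert\leq Ce^{\alpha\ell(g)}$. The method has since reached all simple Lie groups of higher rank (\cite{dLdlS}), their lattices (\cite{dlS}) and, for $SL(3,\R)$, all Banach spaces of non-trivial type (\cite{Yao}). On the compact side, Dumas (\cite{Dum}) determined the optimal regularity for the symmetric pairs of rank one and for the pairs $(U\times U,U)$.

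In all these works, the passage from regularity to rigidity needs rank at least two. There is a good reason for this, since hyperbolic groups never have strong property (T) (\cite{Laf}). The group $Sp(n,1)$, $n\geq2$, has property (T) by a theorem of Kostant (\cite{Kos}), but it has uniformly bounded representations close to the trivial one (\cite{Cow}) and a proper affine action with uniformly bounded linear part (\cite{Nis}, see also \cite{Ver}). In the positive direction, Fisher and Margulis (\cite{FM}) showed that property (T) survives when $C$ is close to $1$ and $\alpha$ is close to $0$. For $\alpha=0$, the value $2n-1$ of the Cowling--Haagerup constant (\cite{CH}) shows that bounded approximations of the trivial representation get worse as $n$ grows.

We show that Lafforgue's method does apply to $Sp(n,1)$ when $n$ is large, and that it gives the exact range of admissible growth rates. The coefficients of $Sp(n)$ that occur are functions of a quaternion $\rho e^{i\theta}$ in the unit ball. By the theorem of Dumas for $U=SU(2)$, they are Lipschitz in $\theta$. At real points this says nothing useful about $Sp(n,1)$. However, in the limit $n\to\infty$ they become holomorphic in $\log\rho$, and the Lipschitz bound persists at the complex point $(\rho,\theta)=(\sqrt{-1},\pi/2)$. There it becomes an exponential decay estimate. The continuation comes from the fact that double cosets form a semigroup in infinite dimension, an idea due to Olshanski (\cite{Ols}).

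\subsection*{Main results}
For $2\leq n<\infty$, let $G_n=Sp(n,1)$ and $K_n=Sp(1)\times Sp(n)$. Let $G_\infty$ and $K_\infty$ be the increasing unions of these groups. We normalise the curvature of $G_n/K_n$ to lie in $[-4,-1]$, denote its origin by $o$, and set $\ell(g)=d(o,go)$. Let $(a_t)$ be the standard one-parameter subgroup with $\ell(a_t)=|t|$.

\begin{definition}
For $C\geq1$ and $\alpha\geq0$, let $\cE_n(C,\alpha)$ be the class of strongly continuous representations $\pi$ of $G_n$ on a complex Hilbert space such that $\Vert\pi(g)\Vert\leq Ce^{\alpha\ell(g)}$ for all $g$. If $n=\infty$, continuity is required on each $G_m$, $m<\infty$. We set
$$\sigma_\pi(t)=P_K\,\pi(a_t)\,P_K,$$
where $P_K=\int_{K_n}\pi(k)\,dk$ if $n<\infty$, and $P_K$ is the strong limit of these averages if $n=\infty$.
\end{definition}

\begin{mainthm}\label{A}
Let $0\leq\alpha<1$ and $C\geq1$. There is $n_0$ such that the following holds for $n_0\leq n<\infty$.
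\begin{enumerate}
\item There is $T>0$ such that every $\pi\in\cE_n(C,\alpha)$ admits a projection $P_\pi$ onto its $G_n$-invariant vectors with $\Vert\sigma_\pi(T)^j-P_\pi\Vert\leq C^22^{-j}$ for all $j\geq1$.
\item Every continuous affine action of $G_n$ with linear part in $\cE_n(C,\alpha)$ has a fixed point.
\end{enumerate}
\end{mainthm}

By \cite{Nis}, $n_0$ must tend to infinity with $C$. In infinite dimension no restriction on $C$ remains, which is strong property (T).

\begin{mainthm}\label{B}
Let $0\leq\alpha<1$, $C\geq1$ and $\pi\in\cE_\infty(C,\alpha)$. There is a projection $P_\pi$ onto the $G_\infty$-invariant vectors such that
$$\Vert\sigma_\pi(t)-P_\pi\Vert\leq\frac{c\,C^4}{1-\alpha}\,e^{-2(1-\alpha)t}\qquad(t\geq1),$$
where $c$ is a universal constant. Every affine action with linear part $\pi$, continuous on each $G_m$ and with a bounded $K_\infty$-orbit, has a fixed point.
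\end{mainthm}

For $\alpha=0$, the rate $e^{-2t}$ is that of the end of Kostant's complementary series, so it cannot be improved. The condition on $\alpha$ cannot be improved either.

\begin{mainthm}\label{C}
For every $2\leq n\leq\infty$, the group $G_n$ has a continuous affine action on a Hilbert space with linear part in $\cE_n(1,1)$, with a $K_n$-fixed point and no $G_n$-fixed point. Moreover, for $\alpha=1$ and any $C>1$, assertion (1) of Theorem \ref{A} fails for every finite $n$.
\end{mainthm}

We note two limitations. The integer $n_0$ comes from a compactness argument and is not explicit. Also, for $\alpha>0$, induction from a cocompact lattice multiplies $C$ by a factor depending on the lattice, so we make no claim that is uniform over lattices.

\subsection*{Organisation of the paper}
Section \ref{sec:prelim} fixes notation and states the two regularity estimates that we need. Section \ref{sec:limit} establishes the analytic continuation for coefficients of $Sp(n)$. Theorems \ref{A} and \ref{B} are proved in Section \ref{sec:rigid}, and Theorem \ref{C} in Section \ref{sec:opt}.

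\section{Preliminaries}\label{sec:prelim}

\subsection{The quaternionic hyperbolic space}
The group $G_n$ preserves the form $|x_0|^2-|x_1|^2-\dots-|x_n|^2$ on the right vector space $\HH^{n+1}$. We identify $G_n/K_n$ with the unit ball of $\HH^n$, where $x$ stands for the line through $(1,x)$. Then $o=0$, $\cosh\ell(g)=|g_{00}|$, and $(q,k)\in K_n$ acts by $x\mapsto kxq^{-1}$. The element $a_t$ is the hyperbolic rotation in the coordinates $x_0,x_1$. Its centraliser in $K_n$ is
$$M_n=\{(q,\mathrm{diag}(q,k')):q\in Sp(1),\ k'\in Sp(n-1)\},$$
and $K_n=Sp(n)M_n$. Let $k\in Sp(n)$, $z=k_{11}$ and $r=\tanh t$. A matrix product gives, for $g=a_{-t}ka_t$,
\begin{equation}\label{conj}
\cosh\ell(g)=\cosh^2t\,|1-r^2z|,\qquad (go)_1=r(z-1)(1-r^2z)^{-1}.
\end{equation}
In the same way, for finite $n$,
\begin{equation}\label{product}
\sigma_\pi(s)\sigma_\pi(t)=\int_{Sp(n)}\sigma_\pi(\ell(a_ska_t))\,dk,
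\end{equation}
where $\cosh\ell(a_ska_t)=|\cosh s\cosh t+z\sinh s\sinh t|$. In particular, the operators $\sigma_\pi(t)$ commute.

Write $x=(\tanh t)\omega$ with $|\omega|=1$, and let $J(t)=\sinh^{4n-1}t\cosh^3t$ be the volume density. The sphere of radius $t$ is the round sphere with the Hopf fibres scaled by $\sinh t\cosh t$ and the other directions by $\sinh t$. A linear function has eigenvalue $4n-1$ on the round sphere and $3$ on the fibres. Hence the Laplacian satisfies $\Delta(h(t)\re\omega_1)=(\mathcal Lh)(t)\re\omega_1$, with
\begin{equation}\label{laplace}
\mathcal Lh=\frac{(Jh')'}{J}-\Big(\frac{4n-4}{\sinh^2t}+\frac{3}{\sinh^2t\cosh^2t}\Big)h.
\end{equation}
A direct computation gives $\mathcal Lr=4r(1-r^2)$ for $r=\tanh t$. It is important that this does not depend on $n$. We also have
\begin{equation}\label{volume}
\frac{\sinh t}{4n\cosh^3t}\leq\frac1{J(t)}\int_0^tJ(s)\,ds\leq\frac{\tanh t}{4n}.
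\end{equation}

\begin{lem}\label{renorm}
Let $\pi\in\cE_n(C,\alpha)$, $n\leq\infty$. There is a $K_n$-invariant Hilbert norm, between $C^{-1}$ and $C$ times the given one, for which $\pi$ is still in $\cE_n(C,\alpha)$.
\end{lem}
\begin{proof}
For $n<\infty$, take $\Vert v\Vert'^2=\int_{K_n}\Vert\pi(k)v\Vert^2dk$. The growth bound persists because $\pi(k)\pi(g)=\pi(kgk^{-1})\pi(k)$ and $\ell(kgk^{-1})=\ell(g)$. For $n=\infty$, take the limit of these norms along a free ultrafilter.
\end{proof}

We say that $\pi$ is \emph{normalised} if it is unitary on $K_n$. For $n=\infty$, the averages over $K_m$ are then decreasing orthogonal projections, so their strong limit $P_K$ exists.

\subsection{Two regularity estimates}
\begin{prop}\label{reg}
There is a universal constant $L$ with the following properties.
\begin{enumerate}
\item Let $\tau$ be a unitary representation of $SO(3)$, and let $\xi,\eta$ be $SO(2)$-invariant unit vectors. The function defined by $c(g_{11})=\langle\tau(g)\xi,\eta\rangle$ satisfies $|c(\delta)-c(0)|\leq L|\delta|^{1/2}$ on $[-1,1]$.
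\item Let $U$ be a unitary representation of $Sp(1)=SU(2)$, and set $S(\theta)=\int_{Sp(1)}U(qe^{i\theta}q^{-1})\,dq$. Then $\Vert S(\theta)-S(\frac\pi2)\Vert\leq L|\theta-\frac\pi2|$ for $|\theta-\frac\pi2|\leq\frac\pi4$.
\end{enumerate}
\end{prop}

The first estimate is Lafforgue's (\cite[Section 2]{Laf}), and is the first case of the rank one theorem of \cite{Dum}. The second is the case of $SU(2)$ in \cite[Section 4.1]{Dum}. It can also be checked directly: on the irreducible representation of dimension $j$, $S(\theta)$ is the scalar $\sin(j\theta)/(j\sin\theta)$, whose derivative is at most $2\sqrt2$ in absolute value on this interval.

\section{Coefficients of $Sp(n)$ for large $n$}\label{sec:limit}

For $n\geq2$, the double coset of $k\in Sp(n)$ under $Sp(n-1)$ is determined by $k_{11}$. Let $\tau$ be a unitary representation of $Sp(n)$ and $P$ the orthogonal projection on the $Sp(n-1)$-invariant vectors. We obtain contractions $T(z)$ of the range of $P$, for $z$ in the closed unit ball of $\HH$, by setting $T(k_{11})=P\tau(k)P$.

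\begin{lem}\label{equi}
If $n\geq4$, $|z|<1$ and $|w|\leq1-|z|$, then
$$\Vert T(z+w)-T(z)\Vert\leq L\Big(\frac{|w|}{1-|z|}\Big)^{1/2}.$$
\end{lem}
\begin{proof}
Let $\xi,\eta$ be $Sp(n-1)$-invariant unit vectors. For a unit vector $x=ke_1\in\HH^n$, set $\xi_x=\tau(k)\xi$ and $\eta_x=\tau(k)\eta$. Then $\langle\xi_y,\eta_x\rangle=\langle T(x^*y)\xi,\eta\rangle$. Write $z=|z|q_0$ and $w=|w|q$ with $q_0,q\in Sp(1)$, and take
$$x=(\sqrt{|z|},\sqrt{1-|z|},0,\dots,0),\qquad y=(\sqrt{|z|}\,q_0,\sqrt{1-|z|}\,q,0,\dots,0).$$
Let $SO(3)$ act on the coordinates $2,3,4$. Its subgroup $SO(2)$ fixes $x$ and $y$, and $x^*gy=z+(1-|z|)g_{11}q$ for $g\in SO(3)$. We conclude by Proposition \ref{reg}(1).
\end{proof}

\begin{definition}
A function $c$ on the open unit ball of $\HH$ is \emph{$n$-admissible with constant $A$} if $c(qzq^{-1})=c(z)$ for all $q\in Sp(1)$, and $c(z)=\langle T(z)\xi,\eta\rangle$ for some unitary representation of $Sp(n)$ and some vectors with $\Vert\xi\Vert\Vert\eta\Vert\leq A$. It is \emph{$\infty$-admissible with constant $A$} if it is the pointwise limit, along a free ultrafilter on the integers $n$, of $n$-admissible functions with constant $A$.
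\end{definition}

We keep the letter $i$ for the quaternion, and write $\mathrm i=\sqrt{-1}$ for the complex scalar.

\begin{prop}\label{holo}
Let $c$ be $\infty$-admissible with constant $A$. Then $\rho\mapsto c(\rho)$ is real analytic on $]0,1[$. Assume moreover that $\theta\mapsto c(\rho e^{i\theta})$ is differentiable at $\pi/2$ for every $\rho\in\,]0,1[$. Then there is a holomorphic function $\Phi$ on $\{\re w<0\}$ such that
$$|\Phi|\leq LA,\qquad \Phi(\log\rho)=\frac{\partial}{\partial\theta}c(\rho e^{i\theta})\Big|_{\theta=\pi/2}\quad(0<\rho<1).$$
\end{prop}
\begin{proof}
Write $c$ as the limit of $c_n=\langle T_n(\cdot)\xi_n,\eta_n\rangle$, with $\Vert\xi_n\Vert\leq A$ and $\Vert\eta_n\Vert\leq1$. The matrices $\mathrm{diag}(q,1,\dots,1)$ give a unitary representation $U_n$ of $Sp(1)$ on the space of $T_n$, with
$$T_n(qz)=U_n(q)T_n(z),\qquad T_n(zq)=T_n(z)U_n(q).$$
Let $S_n(\theta)$ be associated to $U_n$ as in Proposition \ref{reg}(2). Since $c_n$ is invariant by conjugation,
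$$c_n(\rho e^{i\theta})=\langle T_n(\rho)S_n(\theta)\xi_n,\eta_n\rangle.$$

For $\rho\in\,]0,1[$, let $k_\rho$ be the rotation of angle $\arccos\rho$ in the first two coordinates. The operator $T_n(\rho)$ is self-adjoint, because $k_\rho$ and $k_\rho^{-1}$ lie in the same double coset. Computing the first entry of $k_\rho mk_{\rho'}$, we get
$$T_n(\rho)T_n(\rho')=\int_{Sp(n-1)}T_n\Big(\rho\rho'-\sqrt{(1-\rho^2)(1-\rho'^2)}\,m_{22}\Big)\,dm.$$
Since $\int|m_{22}|^2dm=1/(n-1)$, Lemma \ref{equi} shows that $T_n(\rho)T_n(\rho')-T_n(\rho\rho')$ tends to $0$ in norm.

Let $T(\rho),S(\theta),\xi,\eta$ be the corresponding objects in the Hilbert space ultraproduct. The $T(\rho)$ form a multiplicative semigroup of self-adjoint contractions, which is norm continuous on $]0,1[$ by Lemma \ref{equi}. They are positive, as $T(\rho)=T(\sqrt\rho)^2$. Set $B=T(e^{-1})$. Then $T(e^{-s})=B^s$ for rational $s>0$ by uniqueness of positive roots, and for all $s>0$ by continuity. By the spectral theorem, $w\mapsto B^{-w}$ is holomorphic on $\{\re w<0\}$ and $\Vert B^{-w}\Vert\leq1$. Therefore
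$$F(w,\theta)=\langle B^{-w}S(\theta)\xi,\eta\rangle$$
is holomorphic in $w$, and $F(\log\rho,\theta)=c(\rho e^{i\theta})$. Taking $\theta=0$ gives the first assertion.

By Proposition \ref{reg}(2), the holomorphic functions $(F(\cdot,\theta)-F(\cdot,\frac\pi2))/(\theta-\frac\pi2)$ are bounded by $LA$ for $\theta$ near $\frac\pi2$. By assumption they converge on the negative real axis as $\theta\to\frac\pi2$. By Vitali's theorem they converge on the half-plane, and their limit is $\Phi$.
\end{proof}

We apply this to the two quantities in \eqref{conj}.

\begin{coro}\label{key}
Write $r=\tanh t$.
\begin{enumerate}
\item Let $\varphi:\,]1,\infty[\,\to\C$. Assume that for every $t>0$, the function $z\mapsto\varphi(\cosh^4t\,|1-r^2z|^2)$ is $\infty$-admissible with constant $A(t)$. Then $\varphi$ is real analytic and
$$|\varphi'(\cosh2t)|\leq\frac{2LA(t)}{\sinh^22t}.$$
\item Let $t>0$ and $\lambda,\mu\in\C$. If $z\mapsto\lambda\re\big(r(z-1)(1-r^2z)^{-1}\big)+\mu$ is $\infty$-admissible with constant $A$, then $|\lambda|\sinh2t\leq4LA$.
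\end{enumerate}
\end{coro}
\begin{proof}
(1) The map $\rho\mapsto\cosh^4t\,(1-r^2\rho)^2$ is an analytic diffeomorphism from $]0,1[$ onto $]1,\cosh^4t[$. Since $t$ is arbitrary, $\varphi$ is real analytic by Proposition \ref{holo}. As $|1-r^2\rho e^{i\theta}|^2=1-2r^2\rho\cos\theta+r^4\rho^2$, the same proposition gives a function $\Phi$ with
$$\Phi(w)=\tfrac12\sinh^2(2t)\,e^w\,\varphi'(\cosh^4t+e^{2w}\sinh^4t)$$
for real $w<0$. Expanding $\varphi'$ in a power series at $\cosh^4t$, we see that this identity holds for all complex $w$ with $\re w$ sufficiently negative. Thus, for small $s>0$,
$$\Phi\big(\log s+\mathrm i\tfrac\pi2\big)=\tfrac{\mathrm i}2\sinh^2(2t)\,s\,\varphi'(\cosh^4t-s^2\sinh^4t).$$
Both sides are real analytic in $s\in\,]0,1[$, so they agree on this interval. We let $s\to1$ and use $\cosh^4t-\sinh^4t=\cosh2t$.

(2) We have $r(z-1)(1-r^2z)^{-1}=-\frac1r+\frac{1-r^2}r(1-r^2z)^{-1}$. Differentiating the real part in $\theta$ and continuing analytically, we find, with $\rho=e^w$,
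$$\Phi(w)=-\frac{\lambda r(1-r^2)\rho}2\Big(\frac1{(1-\mathrm ir^2\rho)^2}+\frac1{(1+\mathrm ir^2\rho)^2}\Big).$$
Letting $w\to\mathrm i\pi/2$ gives $LA\geq|\lambda|r/(2(1-r^2))=|\lambda|\sinh(2t)/4$.
\end{proof}

\begin{remark}
For $SU(n,1)$, the group $Sp(1)$ is replaced by the circle, whose coefficients have no common modulus of continuity. This is the step where the quaternions are needed.
\end{remark}

\section{Rigidity of $Sp(n,1)$}\label{sec:rigid}

In this section, $\alpha<1$ and $C$ are fixed. All representations are normalised until Section \ref{sec:proofs}. We set
$$\delta(t)=\frac{32LC^2}{1-\alpha}\,e^{-2(1-\alpha)t}.$$

\subsection{The bi-invariant coefficients}
\begin{prop}\label{cauchy}
There are $T_n\to\infty$ and $\varepsilon_n\to0$, with $e^{2T_n}/n\to0$, such that for every $\pi\in\cE_n(C,\alpha)$,
$$\Vert\sigma_\pi(t)-\sigma_\pi(t')\Vert\leq\delta(t)+\varepsilon_n\qquad(1\leq t\leq t'\leq2T_n).$$
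\end{prop}
\begin{proof}
For each $n$, take any $\pi_n\in\cE_n(C,\alpha)$ and any $K_n$-invariant vectors $\xi_n,\eta_n$ of norm at most $1$. Define $\varphi_n(\cosh^2t)=\langle\pi_n(a_t)\xi_n,\eta_n\rangle$. By \eqref{conj},
$$\varphi_n(\cosh^4t\,|1-r^2k_{11}|^2)=\langle\pi_n(k)\pi_n(a_t)\xi_n,\pi_n(a_{-t})^*\eta_n\rangle\qquad(k\in Sp(n)).$$
The vectors $\pi_n(a_t)\xi_n$ and $\pi_n(a_{-t})^*\eta_n$ are $Sp(n-1)$-invariant, so this function of $k_{11}$ is $n$-admissible with constant $C^2e^{2\alpha t}$. By Lemma \ref{equi}, the family $(\varphi_n)$ is equicontinuous on $]1,\infty[$. Along any free ultrafilter, it therefore converges locally uniformly to a function $\varphi$, to which Corollary \ref{key}(1) applies. For $u=\cosh2t\geq2$, we have $e^{2t}\leq2u$ and $\sinh^22t\geq u^2/2$, so that
$$|\varphi'(u)|\leq8LC^2u^{\alpha-2}.$$
Integrating, we get $|\varphi(\cosh^2t)-\varphi(\cosh^2t')|\leq\delta(t)$ for $1\leq t\leq t'$.

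Since all choices were arbitrary, for each $R\geq1$ we have
$$\limsup_{n\to\infty}\ \sup_{\pi}\ \sup_{1\leq t\leq t'\leq R}\big(\Vert\sigma_\pi(t)-\sigma_\pi(t')\Vert-\delta(t)\big)\leq0.$$
It remains to let $T_n$ tend to infinity slowly enough.
\end{proof}

From now on, $o(1)$ denotes a quantity which tends to $0$ as $n\to\infty$, uniformly in $\pi\in\cE_n(C,\alpha)$.

\begin{lem}\label{idem}
For large $n$ and $\pi\in\cE_n(C,\alpha)$, there is an idempotent $Q$ commuting with all the $\sigma_\pi(t)$, such that
$$\Vert Q-\sigma_\pi(T_n)\Vert=o(1),\qquad\sup_{0\leq s\leq1}\Vert\sigma_\pi(s)Q-Q\Vert=o(1).$$
Its range consists of $K_n$-invariant vectors and contains the $G_n$-invariant vectors.
\end{lem}
\begin{proof}
Let $T=T_n$ and $S=\sigma_\pi(T)$. Comparing with $\sigma_\pi(1)$, we see that $\Vert S\Vert$ is bounded independently of $n$ and $\pi$. For $s\leq1$, the operator $\sigma_\pi(s)S$ is by \eqref{product} an average of operators $\sigma_\pi(t)$ with $|t-T|\leq1$. Hence $\Vert\sigma_\pi(s)S-S\Vert=o(1)$ by Proposition \ref{cauchy}.

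If $|k_{11}|\leq\frac12$ and $\cosh T\geq2$, then $T\leq\ell(a_Tka_T)\leq2T$. The other $k\in Sp(n)$ have measure at most $4/n$. Thus
$$\Vert S^2-S\Vert\leq\delta(T)+\varepsilon_n+8Ce^{2T}/n=o(1).$$
We can then define, by the binomial series,
$$Q=\tfrac12+\big(S-\tfrac12\big)\big(1+4(S^2-S)\big)^{-1/2}.$$
This is an idempotent with $\Vert Q-S\Vert=o(1)$. It is a norm limit of polynomials in $S$ taking the value $0$ at $0$ and $1$ at $1$. All the assertions follow.
\end{proof}

\subsection{Invariance of the range}
For a non-unitary representation, bi-invariant coefficients alone do not show that the range of $Q$ is invariant. We use the second part of Corollary \ref{key}.

\begin{prop}\label{invariant}
For large $n$ and every $\pi\in\cE_n(C,\alpha)$, the range $V$ of $Q$ is the space of $G_n$-invariant vectors.
\end{prop}
\begin{proof}
\textbf{Step 1: the Casimir operator on $V$.} Let $\chi$ be a smooth $K_n$-bi-invariant probability density supported in $\{\ell\leq1\}$. The operator $\pi(\chi)$ is an average of the $\sigma_\pi(s)$, $s\leq1$, so it is invertible on $V$ by Lemma \ref{idem}. Hence $V$ consists of smooth vectors, and each element of the enveloping algebra is bounded on $V$.

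Let $\Omega$ be the Casimir operator, normalised so that $f_v(go)=\pi(g)v$ satisfies $\Delta f_v=f_{\Omega v}$ for $v\in V$. It preserves $V$, because $\Omega\pi(\chi)$ is again an integral of the $\sigma_\pi(s)$. The function $P_Kf_v$ is radial, so $(J\sigma_\pi')'=J\sigma_\pi\Omega$ on $V$. Integrating twice, we get on $V$
$$\sigma_\pi(1)-1=\Big(\int_0^1\int_0^t\frac{J(s)}{J(t)}\,\sigma_\pi(s)\,ds\,dt\Big)\Omega.$$
By Lemma \ref{idem} and \eqref{volume}, the operator in parentheses is $\kappa_n(1+o(1))$, where $\kappa_n$ is a scalar with $\inf_nn\kappa_n>0$. The left-hand side is $o(1)$. Therefore
\begin{equation}\label{casimir}
\Vert\Omega|_V\Vert/n=o(1).
\end{equation}

\textbf{Step 2: an almost linear coefficient.} Let $H$ be the generator of $(a_t)$ and $N=\Vert d\pi(H)|_V\Vert$. If $N=0$, then $V$ is fixed by $K_n$ and by $(a_t)$, hence by $G_n$. Assume by contradiction that for infinitely many $n$ there is $\pi$ with $N>0$. Choose a unit vector $v\in V$ such that $\lambda_n=\Vert d\pi(H)v\Vert/N\geq\frac12$, and let $\eta$ be the unit vector in the direction of $d\pi(H)v$. For $w\in V$ and $t\geq0$,
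\begin{equation}\label{growth}
\Vert\pi(a_t)w-w\Vert\leq CNte^{\alpha t}\Vert w\Vert.
\end{equation}
Set $F_w(x)=N^{-1}\langle f_w(x)-w,\eta\rangle$.

The differential of $f_v$ at $o$ is a real-linear $K_n$-equivariant map on $\HH^n$, and $\eta$ is proportional to the image of $e_1$. This has two consequences. First, $\eta$ is orthogonal to the $K_n$-invariant vectors, so that $\Delta F_w=F_{\Omega w}$. Second,
$$F_w(ka_to)=N^{-1}\langle\pi(a_t)w-w,\pi(k^{-1})\eta\rangle\qquad(k\in K_n)$$
is an $M_n$-invariant real-linear form evaluated at $k^{-1}e_1$. Such a form is a multiple of $x\mapsto\re x_1$, and $\re(k^{-1}e_1)_1=\re(ke_1)_1$. Thus, in polar coordinates, $F_w=h_w(t)\re\omega_1$ with
$$\mathcal Lh_w=h_{\Omega w},\qquad|h_w(t)|\leq Cte^{\alpha t}\Vert w\Vert.$$

Let $h=h_v$, so that $h(0)=0$ and $h'(0)=\lambda_n$. With $r=\tanh t$, formula \eqref{laplace} gives
$$\big(Jr^2(h/r)'\big)'=J(r\mathcal Lh-h\mathcal Lr)=Jr\big(h_{\Omega v}-4(1-r^2)h\big).$$
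On $[0,R]$, the right-hand side is at most $C_R(\Vert\Omega|_V\Vert+4)Jr^2$ in absolute value, with $C_R$ independent of $n$. We integrate from $0$, and use that $r$ is increasing together with \eqref{volume} and \eqref{casimir}. This gives
$$|(h/r)'|\leq C_R\frac{\Vert\Omega|_V\Vert+4}{4n}=o(1).$$
Hence $F_v(x)-\lambda_n\re x_1$ tends to $0$, uniformly on $\{d(o,x)\leq R\}$ for each $R$.

\textbf{Step 3: conclusion.} Fix $t>0$. For $k\in Sp(n)$,
$$F_v(a_{-t}ka_to)-F_v(a_{-t}o)=\big\langle\pi(k)N^{-1}(\pi(a_t)v-v),\pi(a_{-t})^*\eta\big\rangle.$$
By \eqref{conj} and the form of $F_v$, this depends only on $\re k_{11}$ and $|k_{11}|$. By \eqref{growth}, it is an $n$-admissible function of $k_{11}$ with constant $C^2te^{2\alpha t}$. Take the limit along a free ultrafilter containing our infinite set of integers, and let $\lambda\geq\frac12$ be the limit of $\lambda_n$. By Step 2 and \eqref{conj}, the function
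$$z\mapsto\lambda\re\big(r(z-1)(1-r^2z)^{-1}\big)+\lambda r$$
is $\infty$-admissible with the same constant. Corollary \ref{key}(2) gives $\sinh2t\leq8LC^2te^{2\alpha t}$. Since $\alpha<1$, this is false for large $t$.
\end{proof}

\subsection{Proof of the rigidity theorems}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{A}]
(1) The change of norm in Lemma \ref{renorm} affects operator norms by a factor at most $C^2$, so we work with the normalised norm. Let $S=\sigma_\pi(T_n)$ and $P_\pi=Q$. By Proposition \ref{invariant}, $QS=SQ=Q$. Hence $S^j-Q=(S-Q)^j$, and $\Vert S-Q\Vert\leq\frac12$ for large $n$.

(2) Write the action as $x\mapsto\pi(g)x+b(g)$ on a Hilbert space $\cH$. Taking a $K_n$-fixed point as origin, we can assume that $b$ vanishes on $K_n$. The cocycle identity then gives
$$\Vert b(g)\Vert\leq C(1+\ell(g))e^{\alpha\ell(g)}\sup_{0\leq s\leq1}\Vert b(a_s)\Vert.$$
For $\varepsilon>0$, define a representation on $\cH\oplus\C$ by
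\begin{equation}\label{extension}
\tilde\pi(g)(x,s)=(\pi(g)x+\varepsilon s\,b(g),s).
\end{equation}
If $\varepsilon$ is small, it belongs to $\cE_n(2C,\frac{1+\alpha}2)$. We increase $n_0$ so that (1) holds for this class. The operator $\sigma_{\tilde\pi}(T)$ preserves the last coordinate, and so does $P_{\tilde\pi}$. Therefore $P_{\tilde\pi}(0,1/\varepsilon)=(x,1/\varepsilon)$ is invariant, which means that $x$ is a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Again we can assume that $\pi$ is normalised, at the cost of a factor $C^2$. Let $\pi_n$ be its restriction to $G_n$, and $Q_n$ the idempotent of Lemma \ref{idem}. For fixed $t\geq1$, Proposition \ref{cauchy} gives
$$\Vert\sigma_{\pi_n}(t)-Q_n\Vert\leq\delta(t)+o(1),$$
and $\sigma_{\pi_n}(t)$ converges strongly to $\sigma_\pi(t)$. Let $P_\pi$ be a cluster point of the bounded sequence $(Q_n)$ for the weak operator topology. Then $\Vert\sigma_\pi(t)-P_\pi\Vert\leq\delta(t)$. By Proposition \ref{invariant}, the range of $Q_n$ is fixed by $G_m$ for all large $n\geq m$, so the range of $P_\pi$ is fixed by $G_\infty$. As $P_\pi$ is the identity on invariant vectors, it is a projection onto them.

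For an affine action, the circumcentre of a bounded $K_\infty$-orbit is $K_\infty$-fixed. We take it as origin and conclude with \eqref{extension} as above.
\end{proof}

\section{Optimality of the results}\label{sec:opt}

We now prove Theorem \ref{C}. The representation is a subquotient of the analytic continuation of the holomorphic discrete series of $U(2,2n)$, as studied by Faraut and Kor\'anyi (\cite{FK}). Its invariant Hermitian form is indefinite. The point is to bound the growth of the associated positive norm independently of $n$.

\subsection{Polynomials on matrices}
Writing quaternions as complex $2\times2$ matrices, we view $\HH^n$ as a real form of $M_{2n\times2}(\C)$. The action of $G_n\subset U(2,2n)$ extends to the operator norm unit ball $\mathcal D$ of this space, and each element is holomorphic near $\overline{\mathcal D}$. Let $Z$ be the upper $2\times2$ block of $X\in M_{2n\times2}(\C)$. Set
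$$p=\Tr Z,\qquad\partial=\frac{\partial}{\partial X_{11}}+\frac{\partial}{\partial X_{22}},\qquad Rf(X)=df_X(XZ).$$
The vector field of $(a_t)$ is $\partial-R$.

We give the polynomials the Fischer product $(\cdot|\cdot)$, for which the monomials $X^\beta$ are orthogonal and $|X^\beta|^2=\beta!$. The adjoint of multiplication by $p$ is $\partial$. Under $GL_{2n}\times GL_2$, the polynomials are the orthogonal sum of the irreducible modules
$$\cP_{k,l}\simeq S_{k,l}(\C^{2n})\otimes S_{k,l}(\C^2),\qquad k\geq l\geq0,$$
and $p\,\cP_{k,l}\subset\cP_{k+1,l}\oplus\cP_{k,l+1}$. These are the Cauchy and Pieri formulas, see \cite[Ch. 5 and 9]{GW}. We write $f_{k,l}$ for the components of $f$.

\begin{lem}\label{poly}
\begin{enumerate}
\item If $f\in\cP_{k,l}$, then $Rf=k\,(pf)_{k+1,l}+(l-1)(pf)_{k,l+1}$.
\item If $k\geq1$ and $f\in\cP_{k,0}$, then $|(pf)_{k,1}|\leq|f|$.
\end{enumerate}
\end{lem}
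\begin{proof}
(1) Let $E_{ab}=\sum_jX_{ja}\,\partial/\partial X_{jb}$. The Casimir operator $\Theta=\sum_{a,b}E_{ab}E_{ba}$ of $GL_2$ acts on $\cP_{k,l}$ by $k^2+l^2+k-l$. The Leibniz rule gives $\Theta(pf)-p\,\Theta f=2Rf+2pf$. We conclude by comparing components.

(2) For $d=2n$ or $d=2$, let $\Pi$ be the orthogonal projection of $\Sym^k\C^d\otimes\C^d$ onto the complement $S_{k,1}(\C^d)$ of $\Sym^{k+1}\C^d$. By Schur's lemma, the map $\cP_{k,0}\otimes\cP_{1,0}\to\cP_{k,1}$ given by multiplication and projection equals $\gamma\,\Pi\otimes\Pi$ for a scalar $\gamma$, under isometric identifications.

We have $\Vert\Pi(e_1^{\otimes k}\otimes e_2)\Vert^2=\frac k{k+1}$. The component of $X_{11}^kX_{22}$ in $\cP_{k,1}$ is its projection on the highest weight vector $X_{11}^{k-1}\det Z$, which has squared norm $\frac k{k+1}|X_{11}^k|^2$. Hence $|\gamma|^2=\frac{k+1}k$.

Set $C_ju=\Pi(u\otimes e_j)$ for $d=2n$, and $D_au=\Pi(u\otimes e_a)$ for $d=2$. Then $\sum_jC_jC_j^*=1$. The operator $D_1^*D_1+D_2^*D_2$ commutes with $U(2)$, so it is a scalar, and evaluation at $e_1^{\otimes k}$ shows that it is $\frac k{k+1}$. The map $f\mapsto(pf)_{k,1}$ is $\gamma(C_1\otimes D_1+C_2\otimes D_2)$. By the Cauchy--Schwarz inequality, its squared norm is at most
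\[|\gamma|^2\,\Vert C_1C_1^*+C_2C_2^*\Vert\,\Vert D_1^*D_1+D_2^*D_2\Vert\leq1.\qedhere\]
\end{proof}

\subsection{The affine action}
Let $\cO$ be the space of functions holomorphic near $\overline{\mathcal D}$ with $f_{k,l}=0$ for all $l\geq2$, taken modulo constants. By Lemma \ref{poly}(1), this vanishing condition is preserved by $R$. It is also preserved by $\partial$. For $f\in\cO$ and $l\geq2$, the analytic function $t\mapsto(f\circ a_t)_{k,l}$ thus vanishes to infinite order at $0$, so $f\circ a_t\in\cO$. As $K_n$ preserves each $\cP_{k,l}$, the formula $\pi(g)f=f\circ g^{-1}$ defines a representation of $G_n$ on $\cO$.

Let $\cH_n$ be the completion of $\cO$ for the $K_n$-invariant norm
$$\Vert f\Vert^2=\sum_{k\geq1}\frac{|f_{k,0}|^2+|f_{k,1}|^2}{(k-1)!}.$$
For a homogeneous polynomial of degree $m$, the quantity $|f|^2/m!$ is at most $\binom{m+4n-1}{m}$ times the supremum of $|f(X)|^2$ on the Euclidean unit sphere, which is contained in $\overline{\mathcal D}$. By the Cauchy estimates, the series therefore converges geometrically for $f\in\cO$, and $g\mapsto\pi(g)f$ is smooth with values in $\cH_n$.

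\begin{prop}\label{rate}
We have $\Vert\pi(g)\Vert\leq e^{\ell(g)}$ for all $g\in G_n$.
\end{prop}
\begin{proof}
Let $f\in\cO$. We expand $\re\langle(\partial-R)f,f\rangle$ using Lemma \ref{poly}(1) and the fact that $\partial$ is the Fischer adjoint of $p$. The coefficient of $\re(pf_{k,l}|f_{k+1,l})$ is $\frac1{(k-1)!}-\frac k{k!}=0$. Only the terms linking $\cP_{k,0}$ to $\cP_{k,1}$ remain, and
$$\re\langle(\partial-R)f,f\rangle=\sum_{k\geq1}\frac{2\re(pf_{k,0}|f_{k,1})}{(k-1)!}.$$
By Lemma \ref{poly}(2), this is at most $\Vert f\Vert^2$ in absolute value. Applying it to $f\circ a_t$, we get $\big|\frac d{dt}\Vert f\circ a_t\Vert^2\big|\leq2\Vert f\circ a_t\Vert^2$, so $\Vert\pi(a_t)\Vert\leq e^{|t|}$. We conclude by the Cartan decomposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Assume first that $n<\infty$. Let $\Lambda(x)=-\log(1-|x|^2)$ on the unit ball of $\HH^n$, and set $b(g)=\Lambda\circ g^{-1}-\Lambda$. This is a cocycle which vanishes on $K_n$. Modulo constants,
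$$b(a_{-t})=\log|\cosh t+x_1\sinh t|^2=\log\det(1+rZ)=\sum_{k\geq1}\frac{(-1)^{k-1}r^k}k\Tr Z^k.$$
Since $R(\Tr Z^k)=k\Tr Z^{k+1}$, none of these terms has a component with $l\geq2$. Thus $b$ takes values in $\cO$, and defines a continuous affine action on $\cH_n$ in which $K_n$ fixes $0$. Its linear part is in $\cE_n(1,1)$ by Proposition \ref{rate}.

The $K_n$-invariant polynomials are spanned by the $|x|^{2k}$. The holomorphic extension of $|x|^2$ is the sum of the determinants of the $n$ blocks of $X$, so $|x|^{2k}$ transforms under $GL_2$ by $\det^k$ and lies in $\cP_{k,k}$. A fixed point of the action would therefore be a multiple $s|x|^2$. The differential of $\Lambda+s|x|^2$ would then be $G_n$-invariant. It vanishes at $o$, so $\Lambda+s|x|^2$ would be constant, which is absurd.

Since $\Vert p\Vert=\sqrt2$, we have $\Vert b(a_t)\Vert\leq\sqrt2(e^{|t|}-1)$. Given $C>1$, the representation \eqref{extension} is thus in $\cE_n(C,1)$ for small $\varepsilon$. Assertion (1) of Theorem \ref{A} for this representation would produce a fixed point, so it fails.

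Finally, the inclusions $\cH_n\subset\cH_{n+1}$ are isometric and compatible with the affine actions. We get an affine action of $G_\infty$ on the completion of their union, with linear part in $\cE_\infty(1,1)$. A suitable permutation of the coordinates sends any polynomial without constant term to a vector orthogonal to it. By density, $0$ is the only $K_\infty$-fixed point. It is not fixed by $G_\infty$, because $b\neq0$.
\end{proof}

\end{document}
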